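\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Many eigenvalues for complex potentials]{Many-eigenvalue counterexamples and sharp Lieb--Thirring exponents for complex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

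\begin{abstract}
We strengthen the B\"ogli--Cuenin counterexample to the Laptev--Safronov conjecture from one eigenvalue to the largest possible number of eigenvalues, up to logarithms. We then determine all exponents, endpoints included, for which a scale-invariant Lieb--Thirring type inequality holds for complex potentials in $L^{\gamma+d/2}(\R^d)$, $d\geq2$, $\gamma\neq1/2$. For $\gamma=1/2$ one half-line of exponents is left undecided.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$, $\gamma>0$ and $q=\gamma+d/2$. For complex-valued $V\in L^q(\R^d)$, let $z_j$ be the eigenvalues of $H_V=-\Delta+V$ outside $\R_+=[0,\infty)$, repeated according to algebraic multiplicity, and put $\delta(z)=\dist(z,\R_+)$. Frank \cite{F1,F3} proved that each of them satisfies
\begin{equation}\label{single}
|z_j|^{\gamma}\Big(\frac{\delta(z_j)}{|z_j|}\Big)^{(\gamma-1/2)_+}\lesssim\|V\|_q^q .
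\end{equation}
Laptev and Safronov \cite{LS} had conjectured that the second factor can be omitted for all $\gamma\leq d/2$. B\"ogli and Cuenin \cite{BC} disproved this for every $\gamma>1/2$ and showed that \eqref{single} is sharp. Their potential has size $\eps$, is supported on an $\eps^{-1}\times\eps^{-1/2}$ tube, and produces the eigenvalue $1+\I\eps$. Our first result is that, at a logarithmic cost, such a potential can produce about $1/\eps$ eigenvalues at once.

\begin{theorem}\label{thm tube}
Let $0<\eps\ll1$, $L=\log(1/\eps)$ and
\[
T=\{(x_1,x')\in\R\times\R^{d-1}:|x_1|<4L\eps^{-1},\ |x'|<4L\eps^{-1/2}\}.
\]
There is a potential with $|V_\eps|\leq5L\eps\one_T$ such that $H_{V_\eps}$ has $\gtrsim\eps^{-1}L^{-2}$ eigenvalues in the rectangle $1\leq\re z\leq2$, $\eps/2\leq\im z\leq5L\eps$.
\end{theorem}

Since $\|V_\eps\|_q^q\lesssim L^{q+d}\eps^{\gamma-1/2}$, each of these eigenvalues violates the conjecture when $\gamma>1/2$. Their number is optimal up to a power of $L$, by the following inequality.

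\begin{theorem}\label{thm square}
If $\gamma\geq1/2$, then
\[
\sum_j\delta(z_j)^{2\gamma}\leq C_{\gamma,d}\Big(\int_{\R^d}|V|^{\gamma+d/2}\,\rd x\Big)^2 .
\]
\end{theorem}

For $\gamma>1/2$, Frank \cite[Th.~1.2]{F3} obtained exponents strictly larger than $2\gamma$, with separate estimates inside and outside a disc. For $\gamma=1/2$, the bound of Frank and Sabin \cite{FS} has an additional small power of $|z_j|$.

For $\gamma<1/2$ the conjecture is true, but the eigenvalues are far from rigid. They can be prescribed almost at will, subject to a Blaschke condition.

\begin{theorem}\label{thm prescribe}
Let $n\geq2$, and let $k_1,\dots,k_J$ be distinct complex numbers with
\[
|k_j|\leq1,\qquad \im k_j\geq1/n,\qquad \sum_j\im k_j\leq1 .
\]
There is a potential $V$ with $\|V\|_p\leq C_d(\log n)^{10}$ for all $p\in[d/2,\infty]$ such that every $k_j^2$ is an eigenvalue of $H_V$.
\end{theorem}

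For instance, there can be $\asymp n$ negative eigenvalues of size $n^{-2}$. So the Cwikel--Lieb--Rozenblum bound, and the Lieb--Thirring bound with $\gamma<1/2$, fail for complex potentials even if only the real negative eigenvalues are counted.

These results are the main steps in the classification of the inequalities
\begin{equation}\label{LT}
\sum_j|z_j|^{\alpha}\Big(\frac{\delta(z_j)}{|z_j|}\Big)^{\beta}\leq C\Big(\int_{\R^d}|V|^{q}\,\rd x\Big)^{\alpha/\gamma},
\end{equation}
where $\alpha>0$, $\beta\in\R$ and $C$ is independent of $V$. The power on the right is forced by scaling.

\begin{theorem}\label{thm main}
Let $d\geq2$ and $\gamma>0$, and exclude the case $\alpha=\gamma=1/2$, $\beta>q$. Then \eqref{LT} holds for all $V\in L^q(\R^d)$ if and only if $\alpha\geq\max(\gamma,1/2)$ and
\begin{equation}\label{cond}
\beta\geq1+\frac{\alpha}{\gamma}\Big(\gamma-\frac12\Big)_+,\qquad
\beta\geq d+\frac{\alpha}{\gamma}\Big(\gamma-\frac d2\Big),\qquad
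(\alpha,\beta)\neq(\gamma,q).
\end{equation}
\end{theorem}

We do not know whether \eqref{LT} holds in the excluded case. For those $\gamma$ and $\beta$, the theorem shows that it holds for all $\alpha>1/2$ and fails for all $\alpha<1/2$.

Previously, \eqref{LT} was known in the following cases.
\begin{itemize}
\item For $\alpha=\gamma\geq1$ and $\beta>q$ it is due to Demuth, Hansmann and Katriel \cite{DHK}, building on Frank, Laptev, Lieb and Seiringer \cite{FLLS}.
\item For $\gamma\leq1/2$, $\beta=1$, $\alpha\geq1/2$ and $\alpha>\gamma(d-1)/(d-q)$ it is due to Frank and Sabin \cite{FS}.
\item Versions with truncated sums are in \cite{F3}.
\end{itemize}
On the negative side, the point $(\gamma,q)$ was ruled out by B\"ogli, Petpradittha and \v Stampach \cite{BPS}. The necessity of the second condition in \eqref{cond} will be read off from the work of B\"ogli and Petpradittha \cite{BP1}. In one dimension, which we do not treat, Cuenin \cite{Cu} has an example in the spirit of Theorem~\ref{thm tube}.

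Cuenin and Frank \cite[Question 3]{CF} asked for the sharp range of \eqref{LT}; Theorem~\ref{thm main} gives it for $d\geq2$, apart from the excluded half-line. They also asked \cite[Question 1]{CF} whether the bound of \cite{DHK} extends to $\gamma<1$. For $d\geq2$ the answer is yes if $\gamma>1/2$ and no if $\gamma<1/2$.

\begin{rem}
For $\gamma<1/2$, Theorem~\ref{thm prescribe} contradicts a half-plane counting bound asserted in one version of the preprint \cite{BP2}. In the notation used there, the proof passes from $\tilde S\phi_j=(\lambda_j+\eps)R\phi_j$ to $\tilde S^{(N)}\Psi=(\sum_j(\lambda_j+\eps))R^{(N)}\Psi$ for $\Psi=\phi_1\wedge\dots\wedge\phi_N$. This step is not valid when $N>1$. The preprint also exists in a version whose title announces a counterexample, which we have not examined in detail. Nothing from either version is used here.
\end{rem}

We briefly describe the proofs and the origin of the ideas in them. For Theorem~\ref{thm tube}, a linear imaginary potential on the tube has accurate quasimodes, of the kind found by Davies \cite{Da}, at all energies in $[1,2]$. A variant of the device in \cite{BC} turns any one of them into an eigenvalue. We add up the resulting corrections with random phases and use plurisubharmonicity of the determinant. Related uses of random perturbations and of plurisubharmonicity are due to Sj\"ostrand \cite{Sj} and Christiansen \cite{Ch1}.

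For Theorem~\ref{thm prescribe}, one period of Gasymov's potential \cite{Ga} serves as an exponentially strong amplifier. Two tiny perturbations that shift the angular momentum in one direction only, as in \cite{Ch2}, then reduce the eigenvalue equation to an interpolation problem. Prescribing eigenvalues through the zeros of an analytic function goes back to Pavlov \cite{Pa}.

The upper bounds use the determinant method of \cite{BGK,DHK,FS,F3}. The new input is a decomposition of the Birman--Schwinger operator in the time variable. It is modelled on Cwikel's splitting \cite{Cw} (see also \cite{HKRV}) and uses the analytic family from the Strichartz estimates in \cite{FS}.

\medskip
\noindent\textbf{Organization of the paper.}
Theorem~\ref{thm tube} is proved in Section 2 and Theorem~\ref{thm prescribe} in Section 3. Section 4 contains the necessity part of Theorem~\ref{thm main}. Section 5 contains the sufficiency part, of which Theorem~\ref{thm square} is the case $\alpha=\beta=2\gamma$.

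\medskip
\noindent\textbf{Notation.}
Implicit constants may depend on $d,\gamma,\alpha,\beta$. We put $a=\alpha/\gamma$, $R(z)=(-\Delta-z)^{-1}$ and
\[
K(z)=K_V(z)=V|V|^{-1/2}R(z)|V|^{1/2}.
\]
The Schatten classes are denoted by $\fS^p$, and $\cN(s;A)$ is the number of singular values of $A$ larger than $s$. We fix a sufficiently large integer $N$. The regularized determinant $D_V(z)=\det_N(1+K_V(z))$ is holomorphic in $\C\setminus\R_+$, and its zeros, with multiplicity, are the $z_j$ \cite[Lemma 3.2, Prop.~4.1]{F3}. For bounded $V$ supported in a fixed bounded set, it also depends holomorphically on $V$.

\section{A counterexample with many eigenvalues}

Throughout this section $V_0=-\I\eps^2x_1\one_T$, so that $|V_0|\leq4L\eps$.

\begin{lemma}\label{lem quasi}
For $\lambda\in[1,2]$ and $z=\lambda+\I\eps$ there is a nonzero $\psi\in C_0^\infty(T)$ with $\|(H_{V_0}-z)\psi\|\leq\eps^2\|\psi\|$.
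\end{lemma}

\begin{proof}
Conjugate by $\e^{\I\sqrt\lambda x_1}$ and put $y=(\eps x_1,\eps^{1/2}x')$. On $T$, the operator $H_{V_0}-z$ becomes $\eps\mathcal P$, where
\[
\mathcal P=-2\I\sqrt\lambda\,\partial_{y_1}-\eps\partial_{y_1}^2-\Delta_{y'}-\I y_1-\I .
\]
Define $\Phi(y)=\int_{|\eta_1|\leq1/\eps}\e^{\I y\cdot\eta}b(\eta)\,\rd\eta$ with
\[
b(\eta)=\exp\big(-\sqrt\lambda\,\eta_1^2-\tfrac{\eps}{3}\eta_1^3-\eta_1\,\eta'\!\cdot\eta'-(\eta'\!\cdot\eta')^2+\I\eta_1\big).
\]
On the domain of integration, $|b|\leq\exp(-\eta_1^2/6-|\eta'|^4/2)$. The same bound, with other constants, holds for $b(\eta+\I\omega)$ when $|\omega|\leq1$.

Since $\partial_{\eta_1}b+(2\sqrt\lambda\eta_1+\eps\eta_1^2+|\eta'|^2-\I)b=0$, integration by parts shows that $\mathcal P\Phi$ consists of boundary terms. Hence $\mathcal P\Phi=\mathcal O(\e^{-c/\eps^2})$ uniformly in $y$. Shifting the contour by $\I y/|y|$ gives
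\[
|\Phi(y)|+|\nabla\Phi(y)|\lesssim\e^{-|y|}+\e^{-c/\eps^2}.
\]
As $\eps\to0$, the function $\Phi$ converges locally uniformly, and uniformly in $\lambda$, to a nonzero real-analytic function. Therefore $\|\Phi\|_{L^2(B(0,1))}\gtrsim1$.

Let $\chi\in C_0^\infty(B(0,2))$ equal $1$ on $B(0,1)$. Then $\|\mathcal P(\chi(\cdot/2L)\Phi)\|\lesssim L^{d/2}\eps^2$, and we obtain $\psi$ by undoing the change of variables.
\end{proof}

The next lemma plays the role of the construction of the potential in \cite{BC}. We use the Takagi factorization in place of the imaginary part of the resolvent, because $H_{V_0}$ is not self-adjoint.

\begin{lemma}\label{lem takagi}
If $z=\lambda+\I\eps\notin\sigma(H_{V_0})$ with $\lambda\in[1,2]$, there is $Q$ with $|Q|\leq\eps^2\one_T$ such that $z$ is an eigenvalue of $H_{V_0+Q}$.
\end{lemma}

\begin{proof}
The operator $G=\one_T(H_{V_0}-z)^{-1}\one_T$ is compact, and $s=\|G\|\geq\eps^{-2}$ by Lemma~\ref{lem quasi}. The antilinear operator $Af=\overline{Gf}$ satisfies $A^2=G^*G$. Choose $f\neq0$ with $A^2f=s^2f$. Put $g=sf+Af$, or $g=\I f$ if that function vanishes. In both cases $g\neq0$ and $Ag=sg$.

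Thus $\psi=(H_{V_0}-z)^{-1}g$ equals $s\bar g$ on $T$, and $g$ is supported in $T$. Let $Q=-g/(s\bar g)$ where $g\neq0$, and $Q=0$ elsewhere. Then $(H_{V_0+Q}-z)\psi=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm tube}}
Choose $\eps$-separated points $\lambda_1,\dots,\lambda_J\in[5/4,7/4]$ with $1/(4\eps)\leq J\leq1/\eps$. Let $\zeta_j=\lambda_j+\I\eps$ and $B_j=B(\zeta_j,\eps/4)$. Call $j$ \emph{empty} if $B_j$ contains no eigenvalue of $H_{V_0}$. For empty $j$, let $Q_j$ be the potential from Lemma~\ref{lem takagi} with $z=\zeta_j$. For the other $j$, let $Q_j=0$. Put
\[
V_w=V_0+2\sum_jw_jQ_j,\qquad w\in\C^J .
\]
If all $|w_j|\leq1$, then $|V_w|\leq5L\eps\one_T$. Let $\mathbb E$ denote the average over the torus $|w_1|=\dots=|w_J|=1$, and define
\[
u(z)=\mathbb E\log|D_{V_w}(z)|-\log|D_{V_0}(z)|,\qquad \im z>0 .
\]
This function has three properties.
\begin{enumerate}
\item[(a)] $u\geq0$, by the submean inequality in each $w_j$.
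\item[(b)] $u(z)=0$ for $\im z>5L\eps$, because then $w\mapsto D_{V_w}(z)$ has no zero in the closed polydisc.
\item[(c)] If $j$ is empty, then $\int_{B_j}u\geq|B_j|\log2$.
\end{enumerate}
To prove (c), use the submean inequality to set $w_i=0$ for $i\neq j$. The remaining entire function of $w_j$ at $z=\zeta_j$ vanishes at $w_j=1/2$, so Jensen's formula gives $u(\zeta_j)\geq\log2$. Since $j$ is empty, $u$ is subharmonic in $B_j$, and (c) follows.

Consider the $C^{1,1}$ function
\[
\varphi(z)=\one_{[1,2]}(\re z)\sin^2(\pi\re z)\,\big(\eps^{-1}\im z-\tfrac12\big)_+^2 ,
\]
cut off smoothly above $\im z=6L\eps$. Below this height we have $\varphi\lesssim L^2$ and $\Delta\varphi\geq0$, because $(\sin^2\pi t)''\geq-4\pi^2\sin^2\pi t$ and $L\eps\ll1$. On the discs $B_j$ we have $\varphi\gtrsim1$ and $\Delta\varphi\gtrsim\eps^{-2}$. Green's formula gives
\[
\mathbb E\sum_i\varphi(z_i(V_w))=\sum_i\varphi(z_i(V_0))+\frac1{2\pi}\int u\,\Delta\varphi .
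\]
By (a) and (b), the last integrand is nonnegative. Every nonempty $j$ contributes $\gtrsim1$ to the first term on the right. By (c), every empty $j$ contributes $\gtrsim1$ to the second. So the left side is $\gtrsim1/\eps$, and for some $w$ there are $\gtrsim\eps^{-1}L^{-2}$ eigenvalues at which $\varphi>0$. They lie in the stated rectangle. \qed

\section{Prescribed eigenvalues}

After rescaling and increasing $n$, we may assume in Theorem~\ref{thm prescribe} that $|k_j|\leq1/8$ and that $n$ is large. Note that $J\leq n$. Put
\[
h=(\log n)^2,\qquad \ell=\lceil100h^2\rceil,\qquad \Omega=\{k:|k|\leq1/4,\ \im k\geq n^{-2}\}.
\]
In this section $P$ stands for $n^C$, with a constant $C=C(d)$ that may change from line to line. Thus $P\e^{-ch}\to0$ for every $c>0$.

Let $r=|x|$ and $\vartheta=\arg(x_1+\I x_2)$. Let $\cH_m\subset L^2(\R^d)$ consist of the functions whose dependence on $\vartheta$ is $\e^{\I m\vartheta}$. We work in
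\[
\cH=\bigoplus_{m\in\ell(2\Z+1)}\cH_m .
\]
The spherical harmonics occurring in $\cH$ have degree at least $\ell$. Those of degree $\ell$ are spanned by the normalized functions $Y_\pm=c\,r^{-\ell}(x_1\pm\I x_2)^\ell$, and
\[
\e^{\pm2\I\ell\vartheta}Y_\mp=Y_\pm .
\]
We abbreviate $r^{-(d-1)/2}u(r)Y_\pm$ by $uY_\pm$ and call these two subspaces the \emph{low channels}. Their orthogonal complement in $\cH$ is $\cH^\perp$. On harmonics of degree $j$, the Laplacian acts as $-\partial_r^2+\lambda_jr^{-2}$ with $\lambda_j=(j+d/2-1)^2-1/4$.

\subsection{The amplifier}
In this section the unperturbed potential is
\[
V_0=-\lambda_\ell r^{-2}\one_{r>\pi}+h^2\e^{2\I r}\one_{\pi<r<2\pi}.
\]
In the low channels, $H_{V_0}$ acts as $-\partial_r^2$ plus a potential equal to $\lambda_\ell r^{-2}$ on $(0,\pi)$, to $h^2\e^{2\I r}$ on $(\pi,2\pi)$, and to $0$ on $(2\pi,\infty)$. At energy $k^2$, let $\phi$ be the solution that is regular at the origin with $\phi'(\pi)=1$. Let $f$ be the solution equal to $\e^{\I k(r-2\pi)}$ for $r\geq2\pi$. Their Wronskian is $F=\phi'(2\pi)-\I k\phi(2\pi)$. Put $I=[3\pi/2,3\pi/2+h^{-2}]$.

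\begin{lemma}\label{lem ode}
For $|k|\leq1/4$, the functions $\phi$, $f$, $F$ are holomorphic in $k$, and
\[
|F|\asymp1,\qquad|\phi(2\pi)|+|\phi'(2\pi)|\lesssim1,\qquad\sup_{[\pi,2\pi]}(|\phi|+|f|)\lesssim\e^h,\qquad\Big|\int_I\phi^2\,\rd r\Big|\asymp\frac{\e^{2h}}{h^4}.
\]
\end{lemma}

\begin{proof}
On $(0,\pi]$, $\phi$ is a multiple of $\sqrt rJ_{\ell+d/2-1}(kr)$. The power series shows that the normalization is possible and that $\phi(\pi)=\mathcal O(1/\ell)=\mathcal O(h^{-2})$.

On $[\pi,2\pi]$, the substitution $\zeta=h\e^{\I(r-\pi)}$ gives Bessel's equation of order $k$. Let $S$ and $C$ be the solutions with Cauchy data $(0,1)$ and $(1,0)$ at $r=\pi$. Then $\phi=S+\phi(\pi)C$, and
\[
S(r)=\tfrac\pi4\big(H^{(1)}_k(h)H^{(2)}_k(\zeta)-H^{(2)}_k(h)H^{(1)}_k(\zeta)\big).
\]
We use the following facts \cite[\S\S10.11, 10.17]{DLMF}. For $|\arg\zeta|\leq\pi/2$,
\[
H^{(1,2)}_k(\zeta)=(2/\pi\zeta)^{1/2}\e^{\pm\I(\zeta-\pi k/2-\pi/4)}(1+\mathcal O(1/\zeta)),
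\]
and this formula may be differentiated. Moreover,
\[
H^{(1)}_k(\e^{\I\pi}\zeta)=-\e^{-\I\pi k}H^{(2)}_k(\zeta),\qquad
H^{(2)}_k(\e^{\I\pi}\zeta)=2\cos(\pi k)H^{(2)}_k(\zeta)+\e^{\I\pi k}H^{(1)}_k(\zeta).
\]
They give, on $[\pi,2\pi]$,
\[
h|S|+|S'|+|C|+h^{-1}|C'|\lesssim\e^{h|\sin r|},
\]
as well as
\[
|S(3\pi/2)|\asymp h^{-1}\e^h,\qquad S'(2\pi)=\cos\pi k+\I\cos2h+\mathcal O(1/h).
\]
Hence $F=\cos\pi k+\I\cos2h+\mathcal O(1/h)$, and $\re\cos\pi k\geq1/\sqrt2$. The bounds on $\phi$ follow at once. Inverting the transfer matrix gives $f(\pi)=\mathcal O(1)$ and $f'(\pi)=\mathcal O(h)$, and thus the bound on $f$. Finally, $|\phi(3\pi/2)|\asymp h^{-1}\e^h$ and $|\phi'|\lesssim\e^h$, so $\phi=\phi(3\pi/2)(1+\mathcal O(1/h))$ on $I$.
\end{proof}

Let $\chi_1=\one_I(r)$ and $\chi_2=\one_{r>2\pi}$.

\begin{lemma}\label{lem res}
For $k\in\Omega$, the resolvent $G=(H_{V_0}-k^2)^{-1}$ exists on $\cH$, and
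\[
\|G|_{\cH^\perp}\|\leq P,\qquad\|\chi_2G\chi_2\|\leq P,\qquad\|\chi_1G\chi_2\|+\|\chi_2G\chi_1\|\leq P\e^h,\qquad\|\chi_1G\chi_1\|\leq P\e^{2h}.
\]
\end{lemma}

\begin{proof}
In the low channels the resolvent kernel is $F^{-1}\phi(\min(r,r'))f(\max(r,r'))$. For $r>2\pi$ we have $|\phi(r)|\leq P\e^{(r-2\pi)\im k}$. The bounds in these channels follow from Lemma~\ref{lem ode} and Schur's test.

On $\cH^\perp$, the self-adjoint operator $A=-\Delta-\lambda_\ell r^{-2}\one_{r>\pi}$ satisfies $A\geq2\ell r^{-2}$, since $\lambda_{\ell+1}-\lambda_\ell\geq2\ell$. Let $g=(H_{V_0}-k^2)u$ with $u\in\cH^\perp$, and let $\varrho=(n^{2(3\pi-r)}-1)_+$. On the support of $\varrho$ we have $2\ell r^{-2}\geq2h^2$, and $|\nabla\varrho|^2\leq8h(\varrho^2+1)$. Taking the real part of $\langle\varrho^2u,g\rangle$, we find
\[
(h^2-1-8h)\|\varrho u\|^2\leq\|\varrho u\|\|\varrho g\|+8h\|u\|^2 .
\]
Hence $\|\varrho u\|\lesssim P\|g\|+\|u\|$. Now $\varrho\geq n^6$ for $r\leq2\pi$, and $\delta(k^2)\geq(\im k)^2\geq n^{-4}$. Therefore
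\[
n^{-4}\|u\|\leq\|(A-k^2)u\|\leq\|g\|+h^2n^{-6}\|\varrho u\|,
\]
which yields $\|u\|\leq P\|g\|$. This proves the claim, because $H_{V_0}-k^2$ is Fredholm of index zero.
\end{proof}

We now couple the two low channels inside the amplifier and remove the tail of $V_0$. Let
\[
U=\e^{-3h/2}\chi_1\e^{-2\I\ell\vartheta},\qquad Z=\lambda_\ell r^{-2}\one_{r>\e^h},\qquad V_1=V_0+U+Z .
\]
For $g\in\cH$ with component $g_+Y_+$ in the first low channel, put $\Lambda_k(g)=\int_{2\pi}^\infty fg_+\,\rd r$. Define
\[
\Gamma(k)=\e^{-3h/2}F^{-2}\int_I\phi^2\,\rd r,\qquad\text{so that}\quad|\Gamma(k)|\asymp h^{-4}\e^{h/2}.
\]

\begin{lemma}\label{lem rankone}
For $k\in\Omega$, the operator $H_{V_1}-k^2$ is invertible on $\cH$, and
\[
\chi_2(H_{V_1}-k^2)^{-1}\chi_2\,g=-\Gamma(k)\Lambda_k(g)\,\chi_2fY_-+E(k)g,
\]
where $E$ is holomorphic and $\|E(k)\|\leq P$.
\end{lemma}

\begin{proof}
First ignore $Z$ and consider the series $\sum_j(-1)^jG(UG)^j$. The operator $G$ preserves each $\cH_m$, and $U$ maps $\cH_m$ to $\cH_{m-2\ell}$. Hence the norm of each term is the supremum over $m$ of its norm on $\cH_m$. For fixed $m$, at most two factors $G$ act in $\cH_{\pm\ell}$; if there are two, they are adjacent. All other factors act in $\cH^\perp$. So the series converges to the resolvent of $H_{V_0+U}$.

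Multiply by $\chi_2$ on both sides and let $P_0$ be the polynomial bound from Lemma~\ref{lem res}. A factor acting in $\cH_{\pm\ell}$ costs $P_0\e^h$ at either end of the product and $P_0\e^{2h}$ in the interior. Thus:
\begin{itemize}
\item the term $j=0$ has norm at most $P_0$;
\item the term $j=2$ has norm at most $P_0^3\e^{3h}\|U\|^2=P_0^3$;
\item the terms $j\geq3$ have norm at most $P_0^{j+1}\e^{4h}\e^{-3jh/2}$, and their sum is $\mathcal O(1)$.
\end{itemize}
In the term $j=1$, split each $G$ into its low part and its part in $\cH^\perp$. The product of the two low parts maps $g$ to $\Gamma\Lambda_k(g)\chi_2fY_-$, by the formula for the kernel. The other three products have norm at most $P_0^2\e^h\|U\|\leq1$.

This proves the assertion for $X=\chi_2(H_{V_0+U}-k^2)^{-1}\chi_2$, and it shows $\|X\|\leq P\e^{h/2}$. Adding $Z$ replaces $X$ by $X(1+ZX)^{-1}$. Since $\|Z\|\leq P\e^{-2h}$, this changes $X$ by $\mathcal O(1)$.
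\end{proof}

\subsection{Interpolation}
For $W\in L^\infty(2\pi,\infty)$ write $\widehat W(k)=\int_{2\pi}^\infty W(r)\e^{2\I k(r-2\pi)}\,\rd r$.

\begin{lemma}\label{lem interp}
There is a linear map $\mathcal L:\C^J\to L^\infty(2\pi,\infty)$ with the following property. If $g$ is continuous on $\Omega$ and holomorphic in its interior, then $W=\mathcal L(g(k_1),\dots,g(k_J))$ satisfies $\widehat W(k_j)=g(k_j)$ for all $j$, and
\[
|W(r)|\lesssim n^2\e^{-2(r-2\pi)/n^2}\sup_\Omega|g| .
\]
\end{lemma}

\begin{proof}
Let $B(k)=\prod_j(k-k_j)/(k-\bar k_j)$. We have
\[
|B(k)|^{-2}=\prod_j\Big(1+\frac{4\im k\im k_j}{|k-k_j|^2}\Big).
\]
The sum of the fractions is $\lesssim\sum_j\im k_j\leq1$ on the arc $|k|=1/4$. On the line $\im k=n^{-2}$ it is at most $16n^{-2}\sum_j(\im k_j)^{-1}\leq16$. Hence $|B|\gtrsim1$ on $\partial\Omega$ and, by reflection, $|B|\lesssim1$ on the line $\im k=-n^{-2}$.

The rational function
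\[
\tilde g(k)=\frac{B(k)}{k+\I}\sum_j\frac{(k_j+\I)\,g(k_j)}{B'(k_j)(k-k_j)}
\]
has no pole in $\im k\geq-n^{-2}$, is $\mathcal O(k^{-2})$ at infinity, and satisfies $\tilde g(k_j)=g(k_j)$. For $k\notin\Omega$, the sum equals
\[
\frac1{2\pi\I}\oint_{\partial\Omega}\frac{(\zeta+\I)g(\zeta)}{B(\zeta)(k-\zeta)}\,\rd\zeta .
\]
So $|\tilde g(k)|\lesssim n^2(1+|k|)^{-2}\sup|g|$ on $\im k=-n^{-2}$. Take
\[
W(r)=\frac1\pi\int_{\im k=-n^{-2}}\tilde g(k)\e^{-2\I k(r-2\pi)}\,\rd k .
\]
This vanishes for $r<2\pi$, obeys the stated bound, and satisfies $\widehat W=\tilde g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm prescribe}}
Let $\mathcal B$ be the ball $\|W\|_\infty\leq\e^{-h/3}$ in the finite-dimensional space $\mathcal L(\C^J)$. For $W\in\mathcal B$ put $\mathcal W=\chi_2W(r)\e^{2\I\ell\vartheta}$. By Lemma~\ref{lem rankone}, $1+\mathcal WE(k)$ is invertible for $k\in\Omega$. Define
\[
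g_k=(1+\mathcal WE(k))^{-1}\mathcal WfY_- .
\]
Since $\mathcal WfY_-=WfY_+$, we have
\[
\Lambda_k(g_k)=\widehat W(k)+e_W(k),\qquad|e_W(k)|\leq P\|W\|_\infty^2 .
\]
The error $e_W(k)$ is holomorphic in $k$ and continuous in $W$. Again by Lemma~\ref{lem rankone},
\[
\big(1+\mathcal W(H_{V_1}-k^2)^{-1}\big)g_k=\big(1-\Gamma(k)\Lambda_k(g_k)\big)\mathcal WfY_- .
\]
Suppose that
\begin{equation}\label{eveq}
\widehat W(k)=\Gamma(k)^{-1}-e_W(k).
\end{equation}
Then $g_k\neq0$, and $(H_{V_1}-k^2)^{-1}g_k$ is an eigenfunction of $H_{V_1+\mathcal W}$ with eigenvalue $k^2$.

Consider the continuous map $W\mapsto\mathcal L\big((\Gamma^{-1}-e_W)(k_j)\big)_{j}$ on $\mathcal B$. By Lemma~\ref{lem interp}, its values have norm at most $P(\e^{-h/2}+\e^{-2h/3})\leq\e^{-h/3}$. Brouwer's theorem provides a fixed point $W$, and it satisfies \eqref{eveq} at every $k_j$.

It remains to estimate $V=V_1+\mathcal W$. Lemma~\ref{lem interp} gives $\|\mathcal W\|_p\leq P\e^{-h/2}\leq1$. For $p\geq d/2$ we therefore have
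\[
\|V\|_p\lesssim\lambda_\ell\|r^{-2}\one_{\pi<r<\e^h}\|_p+h^2\lesssim h^5=(\log n)^{10}. \qed
\]

\section{Necessary conditions}

Assume that \eqref{LT} holds. We derive the conditions of Theorem~\ref{thm main} one by one.

\emph{The condition $\alpha\geq\gamma$.} For $V=-t\one_{B(0,1)}$ and large $t$, there are $\gtrsim t^{d/2}$ eigenvalues in $[-t,-t/2]$. Hence $\alpha+d/2\leq qa$, which means $a\geq1$.

\emph{The condition $\alpha\geq1/2$.} Apply Theorem~\ref{thm prescribe} with $k_j=\I(n+j)/n^2$, $1\leq j\leq n/2$. This gives $n^{1-2\alpha}\lesssim(\log n)^{10qa}$.

\emph{The first condition in \eqref{cond}.} Theorem~\ref{thm prescribe} with $k_j=1/2+j/(4n)+\I/n$, $1\leq j\leq n$, gives $n^{1-\beta}\lesssim(\log n)^{10qa}$. So $\beta\geq1$. Theorem~\ref{thm tube} then gives
\[
L^{-2}\eps^{\beta-1}\lesssim\big(L^{q+d}\eps^{\gamma-1/2}\big)^a,
\]
so $\beta\geq1+a(\gamma-1/2)$.

\emph{The remaining conditions.} We use the following result of B\"ogli and Petpradittha \cite[Cor.~2.5, 2.7]{BP1}. Let $d\geq2$, $p>d/2$, $0<\sigma<1$ and $V=\I t\one_{B(0,1)}$. Then, as $t\to\infty$,
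\[
\sum_j\delta(z_j)^{p-s}|z_j|^{s-d/2}\gtrsim
\begin{cases}t^{p+\sigma s}&\text{if }s>0,\\ t^p\log t&\text{if }s=0.\end{cases}
\]
Choose $p=\alpha+d/2$ and $s=\alpha-\beta+d/2$, so that the sum is the left side of \eqref{LT}. The right side of \eqref{LT} is $\asymp t^{p+(a-1)d/2}$. Letting $\sigma\to1$, we obtain $s\leq(a-1)d/2$; for $s\leq0$ this is trivially true. This is the second condition in \eqref{cond}. The case $s=0$, $a=1$ rules out $(\alpha,\beta)=(\gamma,q)$.

\section{Upper bounds}

We write $z=r\e^{\pm\I\theta}$ with $0<\theta\leq\pi$, so that $\delta(z)\leq r\theta\leq\pi\delta(z)$. The Kato--Seiler--Simon inequality \cite[Th.~4.1]{Si} gives, for $p>d/2$,
\begin{equation}\label{KSS}
\big\||V|^{1/2}|R(z)|^{1/2}\big\|_{\fS^{2p}}^{2p}\lesssim\|V\|_p^p\int\frac{\rd\xi}{|\xi^2-z|^{p}}\lesssim\|V\|_p^p\,r^{d/2-p}\theta^{1-p}.
\end{equation}
By H\"older's inequality, $\|K(z)\|_{\fS^p}^p$ obeys the same bound. Consequently, if $V$ is approximated by its truncations, the determinants converge locally uniformly. By Hurwitz's theorem and Fatou's lemma, we may assume from now on that $V$ is bounded and compactly supported.

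The singular values of $K(z)$ are those of $|V|^{1/2}R(z)|V|^{1/2}$, and they are unchanged under $z\mapsto\bar z$. For $\gamma\leq1/2$ we also need the bound of \cite{F1},
\begin{equation}\label{KRS}
\|K(z)\|\lesssim|z|^{-\gamma/q}\|V\|_q .
\end{equation}

\subsection{Two estimates for singular values}
Fix $q_0\in(d/2,q)$ and let
\[
m(t)=t^{q-q_0}\int_{|V|>t/4\pi}|V|^{q_0}\,\rd x,\qquad\text{so that}\quad\sup_{t>0}m(t)+\int_0^\infty m(t)\frac{\rd t}t\lesssim\|V\|_q^q .
\]

\begin{lemma}\label{lem linear}
If $0<t\leq\pi\delta(z)$, then $\cN(1/2;K(z))\lesssim|z|^{d/2-1}t^{1-q}m(t)$.
\end{lemma}

\begin{proof}
Factorizing $R(z)$ by its polar decomposition shows that
\[
\cN(1/2;K(z))\leq2\cN\big(1/2;|R(z)|^{1/2}|V||R(z)|^{1/2}\big).
\]
The part of $|V|$ below $t/4\pi$ contributes an operator of norm at most $1/4$. To the remaining part we apply \eqref{KSS} with $p=q_0>1$.
\end{proof}

The next lemma is the main new estimate. Put $v=v(x,y)=|V(x)V(y)|^{1/2}$.

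\begin{lemma}\label{lem split}
There is an absolute constant $c>0$ such that, for $\im z>0$,
\[
|V|^{1/2}R(z)|V|^{1/2}=K^\flat(z)+K^\sharp(z),\qquad\|K^\flat(z)\|\leq\tfrac18,\qquad K^\sharp(z)=\int_0^\infty\e^{\I tz}B(t)\,\rd t,
\]
where the kernel of $B(t)$ satisfies $|B(t;x,y)|\lesssim v\,t^{-d/2}\one_{tv>c}$.
\end{lemma}

\begin{proof}
Choose a smooth function $\Psi$ with $\Psi(s)=s$ for $s\leq1$, $\Psi(s)=0$ for $s\geq2$, and $\int_0^\infty\Psi(s)\,\rd s/s=0$. Then $\Psi(s)=\int_\R\psi(\sigma)s^{\I\sigma}\,\rd\sigma$ for $s>0$, where $\psi$ is a Schwartz function with $\psi(0)=0$.

Let $W=|V|^{1/2}$, and let $A(t)$ be the operator with kernel $c\Psi(tv/c)\,\e^{\I t\Delta}(x,y)$. With the convention $W^{\I\sigma}=0$ where $W=0$,
\[
A(t)=c\int_\R\psi(\sigma)(t/c)^{\I\sigma}\,W^{\I\sigma}\e^{\I t\Delta}W^{\I\sigma}\,\rd\sigma .
\]
For small $t$ we have $A(t)=tW\e^{\I t\Delta}W$. So we may define
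\[
K^\flat(z)=\I\int_0^\infty\e^{\I tz}A(t)\frac{\rd t}t,\qquad B(t)=\I\big(W\e^{\I t\Delta}W-t^{-1}A(t)\big).
\]
The decomposition follows from $R(z)=\I\int_0^\infty\e^{\I tz}\e^{\I t\Delta}\,\rd t$. The bound on $B$ follows from $|\e^{\I t\Delta}(x,y)|=(4\pi t)^{-d/2}$.

To estimate $K^\flat$, note that, uniformly in $\re\zeta>0$ and $t_0>0$,
\[
\Big|\int_{t_0}^\infty t^{\I\sigma-1}\e^{-t\zeta}\,\rd t\Big|\lesssim|\sigma|+|\sigma|^{-1}.
\]
Indeed, use $\e^{-t\zeta}=1+\mathcal O(t|\zeta|)$ for $t<1/|\zeta|$, and integrate by parts for $t>1/|\zeta|$. We apply this with $\zeta=\I(\xi^2-z)$ and let $t_0\to0$. The result is
\[
\|K^\flat(z)\|\lesssim c\int|\psi(\sigma)|(|\sigma|+|\sigma|^{-1})\,\rd\sigma .
\]
The integral is finite because $\psi(0)=0$. It remains to take $c$ small.
\end{proof}

Put $\nu(z)=\cN(1;K(z))$. By Lemma~\ref{lem split} we have $\nu(z)\lesssim\|K^\sharp(z)\|_{\fS^2}^2$. Plancherel's theorem and the maximal inequality for $\fS^2$-valued Poisson integrals give, for $y_0\geq0$,
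\begin{equation}\label{Q1}
\int_\R\sup_{y>y_0}\nu(\lambda+\I y)\,\rd\lambda\lesssim\iint v^2\int_{c/v}^\infty\frac{\e^{-2y_0t}}{t^{d}}\,\rd t\lesssim\iint v^{d+1}\e^{-2cy_0/v}.
\end{equation}
Here and below $\iint$ denotes integration over $\R^d\times\R^d$. For $\tau>0$, Lemma~\ref{lem split} also gives
\begin{equation}\label{Q2}
\nu(z)\leq\cN(1/2;K(z+\I\tau))+16\|K^\sharp(z)-K^\sharp(z+\I\tau)\|_{\fS^2}^2 ,
\end{equation}
and, as in \eqref{Q1},
\begin{equation}\label{Q3}
\int_\R\sup_{y>0}\|K^\sharp(\lambda+\I y)-K^\sharp(\lambda+\I y+\I\tau)\|_{\fS^2}^2\,\rd\lambda\lesssim\iint v^2\int_{c/v}^\infty\frac{\min(1,\tau t)^2}{t^{d}}\,\rd t .
\end{equation}

\subsection{Integrated bounds}
Define
\[
M(z)=\operatorname{Tr}\log(1+|K(z)|^N),\qquad J_\alpha(\theta)=\int_0^\infty M(r\e^{\I\theta})\,r^{\alpha-1}\,\rd r .
\]
For a function $J\geq0$ on $(0,\pi]$, let $[J]_\beta=\int_0^\pi J(\theta)\theta^{\beta-2}\,\rd\theta$ if $\beta>1$, and $[J]_1=\sup J$.

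\begin{prop}\label{prop int}
Assume $\alpha\geq\gamma$ and \eqref{cond}. If $\gamma>1/2$, assume also $\alpha\leq2\gamma$. Then $[J_\alpha]_\beta\lesssim\|V\|_q^{qa}$.
\end{prop}

\begin{proof}
We have
\[
M(z)=\int_0^\infty\cN(1;K_{V/s}(z))\frac{Ns^{N-1}}{1+s^N}\,\rd s ,
\]
and we may assume $N>qa$. So it suffices to prove the bound with $\nu$ in place of $M$. By scaling, we take $\|V\|_q=1$. We must then estimate the integral of $\nu\,r^\alpha\theta^{\beta-1}$, with respect to $\frac{\rd r}r\frac{\rd\theta}\theta$ if $\beta>1$, and with respect to $\frac{\rd r}r$ on each ray if $\beta=1$.

Lemma~\ref{lem linear} with $t=r\theta$ reads
\begin{equation}\label{L}
\nu\lesssim r^{-\gamma}\theta^{1-q}m(r\theta).
\end{equation}
If $a=1$, then $\beta>q$, the integrand is $\lesssim\theta^{\beta-q}m(r\theta)$, and we are done.

Now let $a>1$. The assertion becomes weaker as $\beta$ increases. For $\gamma\leq1/2$ it also becomes weaker as $\alpha$ increases, because $\nu=0$ for $r\gg1$ by \eqref{KRS}. We may therefore assume
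\[
\beta=d+a(q-d)\geq1,\qquad1<a\leq2 .
\]
Put $\kappa=r^\gamma\theta^{q-d}$. Then $r^\alpha\theta^{\beta-1}=\kappa^a\theta^{d-1}$, and by \eqref{L} the integrand is $\lesssim\kappa^{a-1}m(r\theta)$. The measure $\frac{\rd r}r\frac{\rd\theta}\theta$ is a constant multiple of $\frac{\rd t}t\frac{\rd\kappa}\kappa$, where $t=r\theta$. Hence, for any fixed $\kappa_0$, the region $\kappa\leq\kappa_0$ contributes $\mathcal O(1)$, both for $\beta>1$ and for $\beta=1$.

If $\theta\geq\pi/4$, then \eqref{L} gives $\nu\lesssim1/\kappa$, so $\nu=0$ for $\kappa>\kappa_0\gg1$. What remains is the region $\kappa>\kappa_0$, $\theta<\pi/4$. There we write $z=\lambda+\I y$ and have
\[
\kappa\asymp\lambda^{d/2}y^{q-d},\qquad r^\alpha\theta^{\beta-1}\asymp\kappa^{a-2}\lambda\,y^{2\gamma-1},\qquad\frac{\rd r}r\frac{\rd\theta}\theta\asymp\frac{\rd\lambda}\lambda\frac{\rd y}y .
\]

\emph{The case $\gamma>1/2$.} Here $\beta>1$ and $\kappa^{a-2}\lesssim1$. By \eqref{Q1}, the contribution is bounded by a constant times
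\[
\int_0^\infty y^{2\gamma-2}\int_\R\nu(\lambda+\I y)\,\rd\lambda\,\rd y\lesssim\iint v^{d+2\gamma}=\|V\|_q^{2q}=1 .
\]

\emph{The case $\gamma\leq1/2$.} Here $q<d$. Let $\tau(\lambda)=\lambda^{d/(2(d-q))}$. For large $\kappa_0$, our region is contained in $\{y\leq\tau(\lambda)\}$, and
\[
\kappa^{a-2}y^{2\gamma-1}\asymp\tau(\lambda)^{2\gamma-1}\big(y/\tau(\lambda)\big)^{\beta-1}.
\]
So both for $\beta>1$ and for $\beta=1$ it suffices to show that
\begin{equation}\label{goal}
\int_0^\infty\nu^*(\lambda)\,\tau(\lambda)^{2\gamma-1}\,\rd\lambda\lesssim1,\qquad\text{where}\quad\nu^*(\lambda)=\sup_{0<y\leq\tau(\lambda)}\nu(\lambda+\I y).
\end{equation}
For $\gamma=1/2$ this is \eqref{Q1} with $y_0=0$.

Let $\gamma<1/2$. By \eqref{KRS} we only need to consider $\lambda\in[\Lambda,2\Lambda]$ with $\Lambda\lesssim1$. Then $\tau:=\tau(\Lambda)\lesssim\Lambda$. We use \eqref{Q2}, estimating its first term by Lemma~\ref{lem linear} with $t=\tau$ and its second term by \eqref{Q3}. Since $\Lambda^{d/2}\tau^{1-q}=\tau^{1-2\gamma}$, we get
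\[
\tau^{2\gamma-1}\int_\Lambda^{2\Lambda}\nu^*\,\rd\lambda\lesssim m(\tau)+\iint v^2\int_{c/v}^\infty\tau^{2\gamma-1}\frac{\min(1,\tau t)^2}{t^d}\,\rd t .
\]
Integrate this with respect to $\rd\Lambda/\Lambda\asymp\rd\tau/\tau$. Because $0<\gamma<1/2$, we have $\int_0^\infty\tau^{2\gamma-2}\min(1,\tau t)^2\,\rd\tau\asymp t^{1-2\gamma}$. Because $q>1$, the left side of \eqref{goal} is therefore
\[
\lesssim1+\iint v^2\int_{c/v}^\infty t^{1-2q}\,\rd t\lesssim1+\iint v^{2q}\lesssim1 . \qedhere
\]
\end{proof}

\subsection{From singular values to eigenvalues}

\begin{lemma}\label{lem jensen}
Let $w\geq0$ be continuous and subharmonic on $\C$, with $w+r|\nabla w|\lesssim r^{1/2}+r^A$ for some $A\in[1/2,N-d)$. Assume that $w$ vanishes outside $\{\theta\geq c\min(1,r^\eta)\}$, where $c>0$ and $0<\eta\leq1/(4d)$. Then
\[
\sum_jw(z_j)\leq\frac1{2\pi}\int M\,\rd(\Delta w).
\]
\end{lemma}

\begin{proof}
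We have
\[
\det(1-(-K)^N)=\prod_{\omega^N=1}\det\nolimits_N(1+\omega K).
\]
So $u=\log|\det(1-(-K)^N)|$ is subharmonic on $\C\setminus\R_+$ with $\Delta u\geq2\pi\sum_j\delta_{z_j}$. By Weyl's inequality, $u\leq M$. On the support of $w$, \eqref{KSS} gives, with constants depending on $V$,
\[
M\lesssim r^{-1/4}\quad(r\leq1),\qquad|u|+M\lesssim r^{d/2-N}\quad(r\gg1).
\]
For the first bound take $p=d/2+1/8$, and for the second take $p=N$.

The function $w_s=(w-s)_+$, $s>0$, is subharmonic, and its support does not meet $\R_+$. Apply Green's formula to $u$ and a smooth truncation of $w_s$ at a large radius. The truncation errors tend to zero by the decay of $u$. We obtain
\[
2\pi\sum_jw_s(z_j)\leq\int M\,\rd(\Delta w_s).
\]
Testing against a bump function shows that $\Delta w_s$ has mass $\lesssim\varrho^{1/2}+\varrho^A$ in the disc $|z|\leq\varrho$, uniformly in $s$. So the contributions of very small and very large $|z|$ are uniformly small. Since $M$ is continuous on $\C\setminus\R_+$ and $\Delta w_s\to\Delta w$ vaguely, we may let $s\to0$.
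\end{proof}

\subsection{Proof of Theorems \ref{thm square} and \ref{thm main}}
It remains to prove \eqref{LT} under the conditions of Theorem~\ref{thm main}. We normalize $\|V\|_q=1$ and write $z_j=r_j\e^{\pm\I\theta_j}$. If $\gamma>1/2$, then \eqref{single} shows that \eqref{LT} for $(a,\beta)$ implies \eqref{LT} for $(a+t,\beta+t(\gamma-1/2))$, $t\geq0$. The two lower bounds for $\beta$ in \eqref{cond} coincide at $a=2$. So we may assume $a\leq2$ when $\gamma>1/2$, and Proposition~\ref{prop int} applies.

For $0<\varphi\leq\pi/2$, let $\omega=\omega(\varphi)=\pi/(2(\pi-\varphi))\in(1/2,1]$. For $\alpha'\geq\omega$, the function
\[
w(z)=r^{\alpha'}\sin\big(\omega(\theta-\varphi)_+\big)
\]
is subharmonic. Its Laplacian consists of the density $(\alpha'^2-\omega^2)r^{-2}w$ and the measure $\omega r^{\alpha'-1}\rd r$ on each of the two rays $\theta=\varphi$. Lemma~\ref{lem jensen} gives, uniformly in $\varphi$,
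\begin{equation}\label{sector}
\sum_jr_j^{\alpha'}(\theta_j-\varphi)_+\lesssim J_{\alpha'}(\varphi)+\int_\varphi^\pi J_{\alpha'}(\theta)\,\rd\theta .
\end{equation}

\emph{The case $\alpha>1/2$.} Take $\alpha'=\alpha$ and $\varphi\leq\varphi_0$, where $\omega(\varphi_0)\leq\alpha$. If $\beta=1$, let $\varphi\to0$. If $\beta>1$, integrate \eqref{sector} against $\varphi^{\beta-2}\rd\varphi$ over $(0,\varphi_0)$. In both cases
\[
\sum_jr_j^\alpha\theta_j^\beta\lesssim[J_\alpha]_\beta\lesssim1 ,
\]
which is \eqref{LT}. This includes Theorem~\ref{thm square}.

\emph{The case $\alpha=1/2$.} Now $\gamma<1/2$. Take $\alpha'=\omega(\varphi)$ in \eqref{sector}. We have $J_\omega\leq J_{1/2}+J_1$, and Proposition~\ref{prop int} applies to both $(1/2,\beta)$ and $(1,\beta)$. If $\beta=1$, we conclude by letting $\varphi\to0$. If $\beta>1$, we obtain
\[
\sum_j\int_0^{\pi/2}r_j^{\omega(\varphi)}(\theta_j-\varphi)_+\,\varphi^{\beta-2}\,\rd\varphi\lesssim1 .
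\]
Fix $\eta\in(0,1/(4d)]$ with $\gamma+\eta(q-1)<1/2$. If $\varphi\leq\theta_j\leq2\pi r_j^\eta$, then $(\omega(\varphi)-1/2)\log(1/r_j)\lesssim1$, and so $r_j^{\omega(\varphi)}\gtrsim r_j^{1/2}$. Hence the eigenvalues with $\theta_j\leq2\pi r_j^\eta$ contribute $\mathcal O(1)$ to \eqref{LT}.

For the other eigenvalues we use
\[
w(z)=\big(\re\sqrt{-z}+\re(-z)^{1/2+\eta}\big)_+=\Big(r^{1/2}\sin\tfrac\theta2+r^{1/2+\eta}\cos\big((\tfrac12+\eta)(\pi-\theta)\big)\Big)_+ .
\]
For $\theta\leq\eta$, the cosine is bounded above by a negative constant. So $w$ vanishes unless $\theta\gtrsim\min(1,r^\eta)$, and it satisfies the hypotheses of Lemma~\ref{lem jensen}. Moreover, $w\geq r^{1/2}\theta/(2\pi)$ when $\theta\geq2\pi r^\eta$.

By \eqref{KSS} and $M\lesssim\min(\|K\|_{\fS^q}^q,\|K\|_{\fS^q}^N)$, on the support of $w$ we have $M\lesssim r^{-\gamma-\eta(q-1)}$ for $r\leq1$ and $M\lesssim r^{-\gamma N/q}$ for $r\geq1$. The mass of $\Delta w$ in $|z|\leq\varrho$ is $\lesssim\varrho^{1/2}+\varrho^{1/2+\eta}$. Therefore
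\[
\sum_{\theta_j\geq2\pi r_j^\eta}r_j^{1/2}\theta_j\lesssim\sum_{i\geq0}2^{-i(1/2-\gamma-\eta(q-1))}+\sum_{i\geq0}2^{i(1/2+\eta-\gamma N/q)}\lesssim1 .
\]
Since $\theta_j^\beta\lesssim\theta_j$, this completes the proof. \qed

\end{document}
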